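# Reaction fronts in a gas of hard spheres: finite speed and a $t^{2/3}$ delay

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the spreading of the reaction $A+B\to 2A$, or of an infection, in a gas of hard spheres governed by the Boltzmann equation. Although the velocities are unbounded, the reaction spreads at a finite speed $c^*$, and traveling fronts exist exactly for the speeds $c\ge c^*$. There are two regimes. For slow reactions, $c^*$ is close to the Fisher-KPP speed. For fast reactions, the decay rate of the leading edge is fixed by the mean free path. The front then lags behind $c^*t$ by an explicit multiple of $t^{2/3}$, in place of the usual logarithm.

## 1. Introduction

We are interested in fronts driven by an autocatalytic reaction in a dilute gas. Two species $A$ and $B$ consist of mechanically identical hard spheres. A collision between them turns $B$ into $A$ with probability $p\in(0,1]$. We also allow the reaction to occur at a near miss, without deflection, with a cross section equal to $q\ge0$ times the geometric one. The total reactive cross section, in the same unit, is $\kappa=p+q$.

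The sum of the two distributions solves the usual Boltzmann equation. We take it to be the Maxwellian $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$, and we write the distribution of $A$ as $Mu$, with $0\le u\le1$. Then
$$\partial_tu+v\cdot\nabla_xu=Ku-\nu u+p\,\Gamma(1-u,u)+q\,(1-u)Ju,\qquad t>0,\quad x,v\in\mathbb R^3, \tag{1.1}$$
where
$$\Gamma(\psi,\chi)(v)=\frac1{4\pi}\int_{\mathbb R^3}\int_{S^2}|v-v_*|\,\psi(v')\chi(v_*')M(v_*)\,d\sigma\,dv_*,\qquad v',v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma,$$
$$K\psi=\Gamma(\psi,1)=\Gamma(1,\psi),\qquad J\psi(v)=\int|v-v_*|\,\psi(v_*)M(v_*)\,dv_*,\qquad \nu=K1=J1 .$$
The unit of length is the mean free path of a very fast particle. The concentration of $A$ is $\rho(t,x)=\int uM\,dv$.

Chemical fronts in the Boltzmann equation have been observed in Monte Carlo simulations since the 1990s [17], and their speed departs from the macroscopic prediction when the reaction is fast [18]. For $q=0$, equation (1.1) is also the epidemic model of Pulvirenti and Simonella [19], without recovery and at mechanical equilibrium. These authors ask for the long time behaviour of local densities in the presence of spatial inhomogeneities. Inhomogeneous solutions were computed numerically in [10].

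The rigorous theory of kinetic reaction fronts has dealt with simpler collision operators. Traveling fronts exist for two velocities [14, 6], where the formula for the minimal speed changes at a critical growth rate. They also exist for bounded velocity sets [20, 12, 7, 4]. For a Gaussian equilibrium and a constant collision frequency there is no traveling front, and the solution spreads like $t^{3/2}$ [7, 5]. The Boltzmann equation falls under neither case. To our knowledge, it was not known whether its fronts exist, or even whether they travel at a finite speed.

For comparison, a localized solution of the Fisher-KPP equation in $\mathbb R^3$ fills a ball of radius $c^*t-\frac5{2\lambda^*}\log t+O(1)$, where $\lambda^*$ is the decay rate of the slowest front [8, 13]. Other corrections occur for branching random walks whose Laplace transform blows up before the optimal exponent is reached [1]. Polynomial corrections $n^b$ with $b<1/2$ were recently established for a class of such walks with independent displacements [9].

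To state our results, we introduce the following operators on $\mathcal H=L^2(M\,dv)$:
$$\mathcal K=(1+p)K+qJ,\qquad L_\lambda=\mathcal K-\nu+\lambda v_1 .$$
Since $\nu(v)\sim|v|$ at infinity, $L_\lambda$ is bounded above only when $|\lambda|\le1$. A barrier of this kind is classical in neutron thermalization [11]. For $0\le\lambda\le1$ let $H(\lambda)$ be the top of the spectrum of $L_\lambda$. We shall see that $H$ is positive, convex and of class $C^1$ on $[0,1]$. We set
$$c^*=\min_{0<\lambda\le1}\frac{H(\lambda)}\lambda,\qquad D=\max\big(0,\,H(1)-H'(1)\big), \tag{1.2}$$
and we call $\lambda^*$ the smallest minimizer.

**Theorem 1 (Traveling fronts).** *Let $p\in(0,1]$ and $q\ge0$.*

**(a)** *There is no traveling front of speed $c<c^*$.*

**(b)** *For every $c\ge c^*$ there is a traveling front $U(x_1-ct,v)$, nonincreasing in its first variable.*

**(c)** *For any front $U$ of speed $c$ and any solution $u$, the energy*
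$$\mathcal E(t)=\iint e^{2\lambda^*(x_1-ct)}\,|u(t,x,v)-U(x_1-ct,v)|^2M\,dv\,dx$$
*satisfies $\mathcal E(t)\le e^{-2\lambda^*(c-c^*)t}\,\mathcal E(0)$.*

We next locate the front that emerges from a *localized* datum $u_0$. By this we mean that $u_0$ takes values in $[0,1]$, is not zero almost everywhere, and vanishes for large $|x|$. We say that the solution *fills the ball of radius $R(t)$* if, for some constant $C$,
$$\lim_{t\to\infty}\ \inf_{|x|\le R(t)-C\sqrt{t\log t}}\rho(t,x)=1,\qquad \lim_{t\to\infty}\ \sup_{|x|\ge R(t)+C\sqrt t}\rho(t,x)=0. \tag{1.3}$$

**Theorem 2 (Diffusive regime).**

**(a)** *If $\kappa$ is small enough, then $D=0$. As $\kappa\to0$ we have $c^*\sim2\sqrt{d\kappa\bar\nu}$, where $\bar\nu=4/\sqrt\pi$ is the mean collision frequency and $d$ is the self-diffusion coefficient.*

**(b)** *If $D=0$, every solution with a localized datum fills the ball of radius $c^*t$.*

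**Theorem 3 (Ballistic regime).**

**(a)** *If $\kappa\ge3$, then $D>0$.*

**(b)** *If $D>0$, then $\lambda^*=1$, $c^*=H(1)$, and every solution with a localized datum fills the ball of radius*
$$R(t)=c^*t-\frac32\,(c^*Dt)^{2/3}.$$

The exponent $2/3$ has a simple heuristic explanation. The chains of collisions that carry the leading edge advance at speed $H'(1)=c^*-D$, so they fall short by a distance $Dt$. A single particle of speed $V$ can cover this distance in one free flight. The extra cost, on a logarithmic scale, is $V^2/2$ to create the particle and $c^*Dt/V$ for the growth lost during the flight. The minimum of the sum is $\frac32(c^*Dt)^{2/3}$.

Some questions remain open. We do not prove convergence to a front profile. When $D=0$ we expect a logarithmic delay, which is below the precision of (1.3). The threshold $\kappa\ge3$ is not optimal, and we do not prove that the ballistic regime occurs with $q=0$. For $(p,q)=(1,0)$, a rough Galerkin approximation with four polynomials gives $H(1)\approx2.8$ and $H'(1)\approx0.9$, which suggests that it does.

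It remains to specify the notions of solution and of front.

**Definition 4.** A *solution* is a measurable function $u$ with values in $[0,1]$ that satisfies (1.1), in integrated form, along the line $t\mapsto x+tv$ for almost every $v$ and all $x$. A *traveling front* of speed $c$ is a solution $U(x_1-ct,v)$ with $U(-\infty,v)=1$ and $U(+\infty,v)=0$ for almost every $v$.

Section 2 treats the linearized problem and shows that both regimes occur. Section 3 locates the front, and Section 4 proves Theorem 1. Our upper bounds and the stability estimate use weighted $L^2$ energies, with the exponential weight tuned so that a quadratic form has a sign, as in [6, 7]. In the ballistic regime we need a different weight for each value of the largest speed reached along a trajectory.

## 2. The linearized problem

We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product and norm of $\mathcal H$, and $B_R$ for the ball of radius $R$ centered at $0$. We set
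$$[v]=1+|v|,\qquad G_\beta(v)=e^{\beta|v|^2/2}.$$
Constants $C$ may depend on $p$ and $q$, and may change from line to line.

### 2.1. The collision operators

The Jensen and Cauchy-Schwarz inequalities give
$$|v|\le\nu(v)\le\sqrt{|v|^2+3},\qquad |J\psi(v)|\le\sqrt{|v|^2+3}\,\|\psi\| . \tag{2.1}$$
Moreover $\inf\nu>0$ and $\int\nu M=\bar\nu$. The usual parametrization of collisions by a unit vector $\omega$ gives, with $s=v\cdot\omega$,
$$K\psi(v)=\frac1{\pi\sqrt{2\pi}}\int_{S^2}\int_{\mathbb R}(s-y)_+e^{-y^2/2}\,\psi\big(v+(y-s)\omega\big)\,dy\,d\omega. \tag{2.2}$$
Hence $K$ has the kernel
$$k(v,w)=\frac1{\pi\sqrt{2\pi}\,|v-w|}\exp\Big(-\frac{(w\cdot(v-w))^2}{2|v-w|^2}\Big).$$
The operators $K$ and $J$ are compact and self-adjoint on $\mathcal H$. For $K$ this is Hilbert's theorem [3, Chapter 7], and $J$ is Hilbert-Schmidt. The formula for $k$ shows that
$$\sqrt{M(v)/M(w)}\,k(v,w)\le C|v-w|^{-1}e^{-|v-w|^2/8}.$$
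From this bound, the formula itself and (2.1), we get
$$k(v,w)\ge\frac{M(w)}{C[v][w]},\qquad|\mathcal K\psi|\le C\|\psi\|\,G_{1/2}. \tag{2.3}$$

**Lemma 5.** *For $0<\beta<1$,*
$$KG_\beta\le\frac2{\beta(1-\beta)|v|}\,G_\beta,\qquad\mathcal KG_\beta\le C_\beta G_\beta,\qquad KG_{1/2}\le4G_{1/2}.$$

*Proof.* In (2.2) we have $|v+(y-s)\omega|^2=|v|^2-s^2+y^2$, and $s$ is uniformly distributed on $[-|v|,|v|]$. After symmetrizing under $(s,y)\mapsto(-s,-y)$, we obtain
$$\frac{KG_\beta}{G_\beta}=\frac1{\sqrt{2\pi}\,|v|}\int_{-|v|}^{|v|}\int_{\mathbb R}|s-y|\,e^{-\beta s^2/2-(1-\beta)y^2/2}\,dy\,ds .$$
The integral over all of $\mathbb R^2$ equals $2\sqrt{2\pi}/(\beta(1-\beta))$, which proves the first bound. The inner integral is bounded in $s$, and $JG_\beta\le C_\beta[v]$, which proves the second. For $\beta=1/2$ the inner integral is at most $2\sqrt\pi\,e^{-s^2/4}\sqrt{s^2+2}\le2\sqrt{2\pi}$, which proves the third. ∎

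### 2.2. The Cauchy problem

We write (1.1) as $(\partial_t+v\cdot\nabla_x+\nu)u=N(u)$, where
$$N(u)=\mathcal Ku-p\,\Gamma(u,u)-q\,uJu .$$
The function $F(s)=s+ps(1-s)$ is increasing on $[0,1]$. Since $ab\le(a^2+b^2)/2$, we have for $0\le u\le1$
$$Ku\le KF(u)\le N(u)\le\mathcal Ku,\qquad\mathcal Ku-N(u)\le\mathcal K(u^2)+q\nu u^2. \tag{2.4}$$
The map $\tilde N(u)=N(u)+q\nu u$ is order preserving on functions with values in $[0,1]$, and $\tilde N(1)=(1+q)\nu$.

Let $S_t$ be the positive semigroup of the linear equation $(\partial_t+v\cdot\nabla_x+\nu)f=\mathcal Kf$, defined by its Duhamel series. Put $L_\xi=\mathcal K-\nu+\xi\cdot v$ for $\xi\in\mathbb R^3$, $|\xi|\le1$. Term by term, we check that for nonnegative data
$$S_t(e^{-\xi\cdot x}\psi)=e^{-\xi\cdot x}e^{tL_\xi}\psi,\qquad\int e^{\xi\cdot x}S_tf\,dx=e^{tL_\xi}\int e^{\xi\cdot x}f\,dx. \tag{2.5}$$

**Lemma 6.** *Each measurable datum with values in $[0,1]$ has a unique solution. Two solutions satisfy $(u-\tilde u)_+(t)\le S_t(u_0-\tilde u_0)_+$. In particular the comparison principle holds, and $u(t)\le S_tu_0$.*

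*Proof.* For existence, iterate the integrated form of $(\partial_t+v\cdot\nabla_x+(1+q)\nu)u=\tilde N(u)$, starting from $0$. The iterates increase and stay below $1$.

Let $g=(u-\tilde u)_+$. The function $a+p(1-a)b$ has partial derivatives in $[0,1]$ and $[0,p]$ on the unit square. Also $(1-u)Ju-(1-\tilde u)J\tilde u\le Jg$ where $u\ge\tilde u$. Hence $(\partial_t+v\cdot\nabla_x+\nu)g\le\mathcal Kg$ along characteristics. We iterate this inequality $n$ times. By Lemma 5 the remainder is at most $(Ct)^nG_{1/4}/n!$, which tends to $0$. ∎

### 2.3. The characteristic equation

We consider the operators $\mathcal K-\nu+P$, where $P(v)$ is either $\xi\cdot v$ with $|\xi|\le1$ or a bounded perturbation of it. Let $h$ be the top of the spectrum, and put $a=h+\nu-P$.

Suppose that $\inf a>0$. By Weyl's theorem $h$ is then an isolated eigenvalue. Since $k>0$, it is simple and has a positive eigenfunction $\psi$. We normalize $\psi$ by $\|\psi\|=1$. It satisfies $a\psi=\mathcal K\psi$.

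**Lemma 7.** *Assume that $\inf a>0$. Let $\beta\in(0,1/2]$, $R_0\ge1$ and $a_0>0$ be such that*
$$a\ge a_0\ \text{ on }B_{R_0},\qquad a(v)|v|\ge16/\beta\ \text{ outside }B_{R_0}.$$
*Then $\psi\le Ce^{R_0^2/4}G_\beta$, where $C$ depends only on $a_0,p,q$. If moreover $\beta=1/4$ and $a\le C_1[v]$, then $\psi\ge C^{-1}[v]^{-2}$, where $C$ also depends on $R_0$ and $C_1$.*

*Proof.* By (2.3), $\psi\le A'G_{1/2}$ for some finite $A'$, and $\psi\le A:=Ce^{R_0^2/4}$ on $B_{R_0}$. We may assume $A\ge q$. Outside $B_{R_0}$, Lemma 5 and (2.1) give
$$\frac{2KG_\beta}a\le\frac{G_\beta}2,\qquad\frac{2KG_{1/2}}a\le\frac{G_{1/2}}2,\qquad\frac{J\psi}a\le\frac{\beta|v|^2}8\le\frac{G_\beta}4 .$$
Induction on $j$ in $\psi=\mathcal K\psi/a$ yields $\psi\le AG_\beta+2^{-j}A'G_{1/2}$. We let $j\to\infty$.

When $\beta=1/4$, this bound forces half of the mass of $\psi^2M$ to lie in a fixed ball, on which $\psi$ is bounded. Hence $\int\psi\,[w]^{-1}M\ge C^{-1}$. The lower bound now follows from $\psi\ge K\psi/a$ and (2.3). ∎

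For $P=\xi\cdot v$, rotation invariance gives $h=H(|\xi|)$. Testing with the constant $1$ and using (2.1), we get $a\ge h\ge\kappa\bar\nu$. The eigenfunctions $\varphi_\xi$ therefore satisfy
$$C^{-1}[v]^{-2}\le\varphi_\xi\le CG_{1/4},\qquad\text{uniformly for }|\xi|\le1. \tag{2.6}$$
We write $\varphi_\lambda$ for $\varphi_{\lambda e_1}$.

**Lemma 8.** *Fix $\lambda\in[0,1]$. Let $(h,\psi)$ be the principal eigenpair for $P=\lambda v_1+W$, and assume that $\psi\le CG_{1/4}$ and $|W|\le\delta|v|$. Then $h=H(\lambda)+\langle W\varphi_\lambda,\varphi_\lambda\rangle+O(\delta^2)$.*

*Proof.* Testing with $\varphi=\varphi_\lambda$ gives the lower bound. Let $\gamma>0$ be the spectral gap of $L_\lambda$, and let $\chi$ be the component of $\psi$ orthogonal to $\varphi$. Since $\langle\psi,\varphi\rangle\ge0$, we have $\|\psi-\varphi\|\le\sqrt2\,\|\chi\|$. Thus
$$h\le H(\lambda)-\gamma\|\chi\|^2+\langle W\varphi,\varphi\rangle+\langle W(\psi+\varphi),\psi-\varphi\rangle .$$
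The last term is at most $C\delta\|\chi\|\le\gamma\|\chi\|^2+C\delta^2/\gamma$. ∎

As $\varphi_\lambda$ is axisymmetric, Lemma 8 shows that $H'(\lambda)=\langle v_1\varphi_\lambda,\varphi_\lambda\rangle$ and that
$$H(|\xi|)=H(\lambda)+H'(\lambda)(\xi_1-\lambda)+O(|\xi-\lambda e_1|^2),\qquad|\xi|\le1. \tag{2.7}$$
The function $H$ is convex, being a supremum of affine functions. It is therefore $C^1$, and $H'(0)=0$ because $\varphi_0$ is radial.

The quantity $D_\lambda=H(\lambda)-\lambda H'(\lambda)$ is nonincreasing, it is positive at $\lambda=0$, and $(H/\lambda)'=-D_\lambda/\lambda^2$. This leaves two cases.

- If $D=0$, then $D_{\lambda^*}=0$ and $c^*=H'(\lambda^*)$.
- If $D>0$, then $\lambda^*=1$ and $c^*=H(1)$.

### 2.4. Proof of Theorems 2.(a) and 3.(a): Both regimes occur

**1- Slow reactions.** The operator $K-\nu$ is nonpositive. It has the isolated simple eigenvalue $0$, with eigenfunction $1$. The perturbation $pK+qJ+\lambda v_1$ is relatively bounded, so analytic perturbation theory [16, Chapter VII] gives
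$$H(\lambda)=\kappa\bar\nu+d\lambda^2+O(\kappa^2+\kappa\lambda+\lambda^3),\qquad d=\langle v_1,(\nu-K)^{-1}v_1\rangle>0 .$$
For $\lambda=\mu\sqrt\kappa$ we get $H/\lambda=\sqrt\kappa\,(\bar\nu/\mu+d\mu+o(1))$, locally uniformly in $\mu>0$. Since $D_\lambda$ is monotone, it follows that $\lambda^*\sim\sqrt{\kappa\bar\nu/d}$ and $c^*\sim2\sqrt{d\kappa\bar\nu}$. For small $\kappa$ we have $\lambda^*<1$, hence $D=0$.

**2- Fast reactions.** Let $H=H(1)$, $\varphi=\varphi_1$ and $G=G_{1/2}$. Since $H\varphi\le\mathcal K\varphi$, we have
$$H\sqrt{H'(1)}\le\big\|\sqrt{(v_1)_+}\,\mathcal K\varphi\big\| .$$
We use $(K\varphi)^2\le KG\cdot K(\varphi^2/G)$, Lemma 5 and the symmetry of $K$:
$$\big\|\sqrt{|v|}\,K\varphi\big\|^2\le8\,\langle G,K(\varphi^2/G)\rangle=8\,\langle KG/G,\varphi^2\rangle\le32 .$$
By (2.1),
$$\big\|\sqrt{(v_1)_+}\,J\varphi\big\|^2\le\int(v_1)_+(|v|^2+3)M\,dv=\frac7{\sqrt{2\pi}}<3 .$$
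For $\kappa\ge3$ we deduce, as $p\le1$ and $\bar\nu>9/4$,
$$H\sqrt{H'(1)}\le2\sqrt{32}+(\kappa-1)\sqrt3\le5\kappa<(\kappa\bar\nu)^{3/2}\le H^{3/2}.$$
Therefore $H'(1)<H(1)$. ∎

## 3. Location of the front: Proof of Theorems 2.(b) and 3.(b)

We put $R(t)=c^*t-\frac32(c^*Dt)^{2/3}$ in both regimes, and $\Lambda(t)=\sqrt{t\log t}$.

### 3.1. The upper bound

By Lemma 6 and the invariance under rotations and translations, it suffices to bound $f=S_t\mathbf 1_{x_1\le0}$. From $\mathbf 1_{x_1\le0}\le e^{-\lambda^*x_1}$ and (2.5) we get
$$\int fM\,dv\le e^{-\lambda^*x_1}\langle1,e^{tL_{\lambda^*}}1\rangle\le e^{-\lambda^*(x_1-c^*t)} .$$
This settles the case $D=0$. We now assume $D>0$, and we write $H=H(1)=c^*$.

**1- Choice of the weights.** Trajectories of bounded speed tolerate a weight slightly steeper than $e^{x_1}$. For large integers $n$ we set
$$\delta_n=H\big(n^{-1}-n^{-3/2}\big),\qquad P_n=v_1+\delta_nv_1\mathbf 1_{B_{n+1}} .$$
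Let $h_n,a_n,\psi_n$ be the corresponding objects of Section 2.3. We have $h_n\le2H$, and testing with $\varphi_1$ gives $h_n\ge H-C/n$. Since $a_n\ge h_n-\delta_n|v|\mathbf 1_{B_{n+1}}$, we find that $a_n\ge H/4$ on $B_{n/2}$ and $a_n\ge H/(2\sqrt n)$ everywhere. In particular
$$a_n(v)\,|v|\ge\frac H4\min\big(|v|,\sqrt n\big).$$

We first apply Lemma 7 with $\beta=1/4$ and a fixed $R_0$. It shows that $\psi_n$ satisfies (2.6), uniformly in $n$. Lemma 8 then gives
$$h_n=H+\delta_nH'(1)+O(n^{-2}). \tag{3.1}$$
We apply Lemma 7 again, with $\beta=64/(H\sqrt n)$ and $R_0=\sqrt n$. It gives $\psi_n\le e^{Cn^{3/2}}$ on the shell $\Sigma_n=B_{n+1}\setminus B_n$, so that
$$\|\mathbf 1_{\Sigma_n}\psi_n\|^2\le e^{-n^2/2+Cn^{3/2}}. \tag{3.2}$$

**2- Energy estimate for each shell.** Let $S^n_t$ be obtained from the Duhamel series of $S_t$ by keeping only the trajectories whose velocities all lie in $B_n$. The functions $f_n=S_t^n\mathbf 1_{x_1\le0}$ increase to $f$.

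Fix $n$. Let $E_t$ and $E'_t$ be the semigroups generated by $\mathcal K-\nu+(1+\delta_n)v_1$ restricted to $B_n$ and to $B_{n+1}$, extended by zero. They are symmetric and positive, and both are dominated by $e^{t(\mathcal K-\nu+P_n)}$. Hence
$$\int f_nM\,dv\le e^{-(1+\delta_n)x_1+h_nt}. \tag{3.3}$$
Splitting trajectories at their first visit to $\Sigma_n$, we have
$$E_t'-E_t=E'_t\mathbf 1_{\Sigma_n}+\int_0^tE'_{t-s}\mathbf 1_{\Sigma_n}\mathcal KE_s\,ds .$$
Now $E_s\psi_n\le E'_s\psi_n\le e^{h_ns}\psi_n$, and $\mathcal K\psi_n=a_n\psi_n\le Cn\psi_n$ on $\Sigma_n$. By symmetry,
$$\langle\psi_n,(E'_t-E_t)\psi_n\rangle\le(1+Cnt)\,e^{h_nt}\,\|\mathbf 1_{\Sigma_n}\psi_n\|^2 .$$
The operator $S_t^{n+1}-S_t^n$ is positive, and $1\le Cn^2\psi_n$ on $B_{n+1}$. We use the latter bound twice, once for the datum and once for the average in $v$. Together with (3.2) it gives
$$\int(f_{n+1}-f_n)M\,dv\le(1+t)\,e^{-(1+\delta_n)x_1+h_nt}\,e^{-n^2/2+Cn^{3/2}}. \tag{3.4}$$

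**3- Summation.** Let $t$ be large. Put $V=(HDt)^{1/3}$ and $n_1=\lfloor V/2\rfloor$. Suppose that $x_1\ge Ht-y$, with $0\le y\le2V^2$. For $n\ge n_1$, (3.1) gives
$$-(1+\delta_n)x_1+h_nt\le(1+\delta_n)y-\delta_nDt+\frac{Ct}{n^2}\le y-\frac{V^3}n+CV^{3/2}.$$
We add (3.3) for $n=n_1$ and (3.4) for all $n\ge n_1$:
$$\int fM\,dv\le e^{y+CV^{3/2}}\Big(e^{-2V^2}+\sum_{n\ge n_1}e^{-V^3/n-n^2/2+Cn^{3/2}}\Big).$$
For $n\le3V$ we use $V^3/n+n^2/2\ge\frac32V^2$. For $n>3V$ the terms are at most $e^{-n^2/4}$. Therefore
$$\int fM\,dv\le\exp\Big(y-\frac32V^2+C\sqrt t\Big).$$
The choice $y=\frac32V^2-(C+1)\sqrt t$ proves the second limit in (1.3). ∎

### 3.2. Growth of a small population

In this section $u$ is an arbitrary solution. We measure its local size by
$$m(t,x)=\int_{|y-x|<1}\int u(t,y,w)\,[w]^{-2}M(w)\,dw\,dy .$$

**Lemma 9.** *There are $c_1\in(0,1]$ and $C_0>0$ such that*
$$u(t+T,z,v)\ge c_1[v]^{-2}\,m(t,x)\qquad\text{if }3\le T\le6,\ |z-x|\le2, \tag{3.5}$$
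$$m(t+T,x')\ge e^{-C_0T}m(t,x)\qquad\text{if }T\ge3(1+|x-x'|). \tag{3.6}$$

*Proof.* Since $N(u)\ge Ku$, we may keep only the trajectories with two collisions, at times $t+s_1<t+s_2$. Let $w,w',v$ be their successive velocities. They start from
$$y=z-(T-s_2)v-(s_2-s_1)w'-s_1w,$$
and they carry the weight
$$k(v,w')\,k(w',w)\,e^{-\nu(w)s_1-\nu(w')(s_2-s_1)-\nu(v)(T-s_2)} .$$
We restrict the integral to $s_1<1/[w]$, $T-s_2<1/[v]$ and $|y-x|<1$. Then $1\le s_2-s_1\le6$ and $|w'|\le5$. By (2.1) and (2.3), the weight is at least $M(w)/(C[v][w])$. The change of variables $w'\mapsto y$, followed by integration in $s_1$ and $s_2$, gives (3.5).

It follows that $m(t+T,x')\ge C^{-1}m(t,x)$ for $3\le T\le6$ and $|x'-x|\le1$. We obtain (3.6) from $\lfloor T/3\rfloor$ such steps. ∎

The next lemma says that a small population grows at the linear rate along suitable rays. We control the nonlinearity by a power $u^{1+\eta}$, a device familiar from branching random walks [2].

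**Lemma 10.** *Let $\lambda\in(0,1]$ satisfy $D_\lambda\ge0$. There are $C$ and $T_0$ with the following property. For all $t,x$, every unit vector $e$ and every $T\ge T_0$, there is a point $x'$ such that*
$$|x'-x-H'(\lambda)Te|\le C\sqrt T,\qquad m(t+3+T,x')\ge e^{-C\Lambda(T)}\min\big(1,e^{D_\lambda T}m(t,x)\big).$$

*Proof.* We may take $t=0$, $x=0$ and $e=e_1$. Let $\chi(y,v)=\mathbf 1_{B_1}(y)\mathbf 1_{B_1}(v)$, and put
$$\varepsilon=\frac{c_1}4\,e^{-B\Lambda(T)}\min\big(m(0,0),e^{-D_\lambda T}\big),$$
where $B>0$ will be fixed below. By (3.5) and comparison, $u(3+\cdot)\ge\tilde u$, where $\tilde u$ is the solution with datum $\varepsilon\chi$. We write $z=y-H'(\lambda)Te_1$ and $\theta=T^{-1/2}$.

**1- The linear evolution.** Define
$$\mu(z)=e^{(\lambda-\theta)z_1-D_\lambda T}\int_{B_1}S_T\chi(y,v)\,M\,dv .$$
For $|\zeta|\le\theta$ the vector $\xi=(\lambda-\theta)e_1+\zeta$ satisfies $|\xi|\le1$. By (2.5),
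$$\int e^{\zeta\cdot z}\mu(z)\,dz=e^{-(\xi_1H'(\lambda)+D_\lambda)T}\,\langle\mathbf 1_{B_1},e^{TL_\xi}\mathbf 1_{B_1}\rangle\int_{B_1}e^{\xi\cdot y}\,dy .$$
By the spectral theorem and (2.6), the scalar product is comparable to $e^{TH(|\xi|)}$. By (2.7), the whole expression then lies between two positive constants. We take $\zeta=0$ and $\zeta=\pm\theta e_i$, and we use Markov's inequality. This gives $A,c_2>0$, independent of $T$, such that
$$\int_{|z|\le A\sqrt T}\mu(z)\,dz\ge c_2. \tag{3.7}$$

**2- Control of the nonlinear terms.** Let $\eta=\sqrt{\log T/T}\le1/2$ and $\lambda'=\lambda/(1+\eta)$. By Lemma 6, (2.5) and (2.6),
$$\tilde u(s)\le C\varepsilon\, e^{-\lambda'y_1+H(\lambda')s}G_{1/4}.$$
By (2.7), $(1+\eta)H(\lambda')\le H(\lambda)+\eta D_\lambda+C\eta^2$. Since $\tilde u^2\le\tilde u^{1+\eta}$, (2.4) and Lemma 5 give
$$\big(\mathcal K\tilde u-N(\tilde u)\big)(s)\le C\varepsilon^{1+\eta}e^{-\lambda y_1+(H(\lambda)+\eta D_\lambda+C\eta^2)s}\,[v]G_{3/8}.$$
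The function $[v]G_{3/8}$ belongs to $\mathcal H$. Duhamel's formula and (2.5) therefore yield
$$\int\big(\varepsilon S_T\chi-\tilde u(T)\big)M\,dv\le CT\varepsilon\,\big(\varepsilon e^{D_\lambda T}\big)^\eta e^{C\eta^2T}e^{-\lambda z_1+D_\lambda T}\le\varepsilon\,T^{C-B}e^{-\lambda z_1+D_\lambda T},$$
where $C$ does not depend on $B$. The integrand on the left is nonnegative. Combining this with (3.7), we find
$$\int_{|z|\le A\sqrt T}e^{(\lambda-\theta)z_1-D_\lambda T}\int_{B_1}\tilde u(T)M\,dv\,dz\ge\varepsilon\big(c_2-CT^{C+3/2-B}\big)\ge\frac{c_2\varepsilon}2,$$
provided $B$ and $T_0$ are large. On the domain of integration, $e^{(\lambda-\theta)z_1}\le e^{A\sqrt T}$. This domain is covered by $CT^{3/2}$ unit balls, and the center of one of them is the required point $x'$. ∎

**Lemma 11.** *Let $g_0:\mathbb R^3\to[0,1]$ be measurable and not zero almost everywhere. Define $g_{n+1}=KF(g_n)/\nu$. Then $g_n\to1$ pointwise.*

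*Proof.* We have $0\le g_n\le1$. The numbers $I_n=\langle\nu,g_n\rangle$ satisfy $I_{n+1}=I_n+p\langle\nu,g_n(1-g_n)\rangle$. Hence $I_n\ge I_0>0$ and $\langle\nu,g_n(1-g_n)\rangle\to0$. The first fact and (2.3) give $g_{n+1}\ge C^{-1}[v]^{-2}$, uniformly in $n$. The second then shows that $g_n\to1$ in $M$-measure. We conclude by dominated convergence in $g_{n+1}\ge Kg_n/\nu$. ∎

**Lemma 12.** *There is a constant $C$, and for each $\epsilon>0$ a time $T_\epsilon$, such that if $m(t,x)\ge e^{-A}$ with $A\ge1$, then*
$$\rho(t',x)\ge1-\epsilon\qquad\text{for all }t'\ge t+CA+T_\epsilon .$$

*Proof.* Choose $\lambda>0$ so small that $D_\lambda>3C_0H'(\lambda)$. We apply Lemma 10 with a large fixed $T$, and we return to $x$ by (3.6), in time $3(1+H'(\lambda)T+C\sqrt T)$. This gives constants $T_1,m_1>0$ such that
$$m(t+T_1,x)\ge\min\big(m_1,2m(t,x)\big).$$
We iterate this inequality and use (3.6) at intermediate times. We obtain a fixed $m_0>0$ such that $m(t',x)\ge m_0$ for all $t'\ge t+CA$.

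By (3.5), comparison and translation invariance, it remains to prove that $\int u^\flat(t,0,v)M\,dv\to1$, where $u^\flat$ is the solution with datum $c_1m_0\chi/4$. The previous paragraph applies to $u^\flat$. Together with Lemma 9, it gives
$$\liminf_{t\to\infty}u^\flat(t,x,v)\ge g_0(v):=c_1m_0[v]^{-2}\qquad\text{for every }x .$$
By (2.4),
$$u^\flat(t,x,v)\ge\int_0^te^{-\nu s}\,KF(u^\flat)(t-s,x-sv,v)\,ds .$$
Fatou's lemma allows us to replace $g_0$ by $g_1$, and then by every $g_n$. We conclude with Lemma 11. ∎

### 3.3. The lower bound

Here we only assume that $u_0$ is not zero almost everywhere. After a translation, $m(0,0)>0$.

We claim that for large $T$ there are numbers $t_T\sim T$ and $X_T=R(t_T)+O(T^{1/3})$, continuous in $T$, with the following property. For every unit vector $e$ and every $\epsilon>0$,
$$\rho(t,X_Te)\ge1-\epsilon\qquad\text{for }t\ge t_T+C\Lambda(T)+T_\epsilon. \tag{3.8}$$
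By (3.6) and Lemma 12, it suffices to find a point within distance $C\sqrt T$ of $X_Te$ at which $m\ge e^{-C\Lambda(T)}$ at some time $t_T+O(1)$.

**1- The diffusive regime.** We take $t_T=T$ and $X_T=c^*T$, and we apply Lemma 10 with $\lambda=\lambda^*$.

**2- The ballistic regime.** Write $H=c^*$ and set
$$V=(HDT)^{1/3},\qquad\tau=V^2/H,\qquad\text{so that }V\tau=DT .$$
Let $|v-Ve|\le1/\tau$ and $|z-DTe|\le1$. Then $|z-\tau v|\le2$. By (3.5) and one free flight,
$$u(3+\tau,z,v)\ge C^{-1}[v]^{-2}e^{-\nu(v)\tau}.$$
For these velocities, (2.1) gives $\nu(v)\tau\le DT+CV$, and $M(v)\ge C^{-1}e^{-V^2/2}$. Hence
$$m(3+\tau,DTe)\ge e^{-DT-V^2/2-CV}.$$
From this point we apply Lemma 10 with $\lambda=1$, for the duration $T'=T+V^2/(2D)$. The factor $e^{DT'}$ compensates the loss $e^{-DT-V^2/2}$. We may therefore take
$$t_T=\tau+T',\qquad X_T=DT+H'(1)T' .$$
Indeed,
$$Ht_T-X_T=H\tau+D(T'-T)=\frac32V^2=\frac32(HDt_T)^{2/3}+O(T^{1/3}).$$

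**3- Conclusion.** Lemmas 9 and 12 show that $\rho\to1$ uniformly on bounded sets. Every point far enough from the origin has the form $x=X_Te$.

Suppose that $|x|\le R(t)-C'\Lambda(t)$ and that $t$ is large. Then $T\le Ct$, and $R(t_T)\le R(t)-C'\Lambda(t)/2$. Since $0<R'\le c^*$ for large arguments, we get $t-t_T\ge C'\Lambda(t)/(2c^*)$. If $C'$ is large enough, independently of $\epsilon$, then (3.8) applies for all large $t$. This proves the first limit in (1.3). ∎

## 4. Traveling fronts: Proof of Theorem 1

### 4.1. Proof of Theorem 1.(a): Nonexistence for $c<c^*$

Suppose that $U$ is a front of speed $c<c^*$, and pick $c'$ with $\max(c,0)<c'<c^*$. The lower bound of Section 3.3 does not use the support of the datum, so it applies to $U$. It gives
$$\int U\big((c'-c)t,v\big)M\,dv\to1\qquad\text{as }t\to\infty .$$
This contradicts $U(+\infty,\cdot)=0$. ∎

### 4.2. Proof of Theorem 1.(b): Existence for $c\ge c^*$

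We use a monotone iteration with a vanishing obstacle, in the spirit of Weinberger [15]. A profile $U$ gives a solution of speed $c$ if it is a fixed point of
$$\mathcal TU(z,v)=\int_0^\infty e^{-(1+q)\nu(v)s}\,\tilde N(U)\big(z+(c-v_1)s,v\big)\,ds .$$
On functions with values in $[0,1]$, this map preserves order and preserves monotonicity in $z$. Moreover $\mathcal T1=1$.

**1- A supersolution.** Write $\lambda=\lambda^*$ and $\overline U=\min(1,e^{-\lambda z}\varphi_\lambda)$. Since $H(\lambda)\le c\lambda$, (2.4) gives
$$\tilde N(\overline U)\le(\mathcal K+q\nu)\overline U\le\big((1+q)\nu+\lambda(c-v_1)\big)\,e^{-\lambda z}\varphi_\lambda .$$
Therefore $\mathcal T\overline U\le\overline U$.

**2- The obstacle problem.** For $j\ge1$ we iterate $U\mapsto\max(\mathcal TU,\overline U/j)$, starting from $0$. The iterates increase to a function $U_j\le\overline U$, which is nonincreasing in $z$ and satisfies
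$$0\le U_j-\mathcal TU_j\le1/j .$$
Clearly $U_j(+\infty,\cdot)=0$. The limit $g=U_j(-\infty,\cdot)$ satisfies $g\ge1/j$ and $\nu g\ge N(g)\ge KF(g)$. So $g$ dominates the sequence of Lemma 11 started from $g$, and thus $g=1$.

We may therefore translate $U_j$ so that $\int U_jM\,dv$ is at least $1/2$ for $z<0$ and at most $1/2$ for $z>0$.

**3- Passage to the limit.** By Helly's theorem and a diagonal extraction, a subsequence of $U_j(z,\cdot)$ converges weakly-$*$ in $L^\infty(\mathbb R^3)$, for almost every $z$, to a limit $U(z,\cdot)$. This limit is nonincreasing in $z$.

Let us test the quadratic terms $\Gamma(U_j,U_j)$ and $U_jJU_j$ against $\phi M$, with $\phi$ bounded. After exchanging pre- and post-collisional variables in the first one, both take the form
$$\iint U_j(z,v)\,U_j(z,v_*)\,\Phi(v,v_*)\,dv\,dv_*,\qquad\Phi\in L^1(\mathbb R^6).$$
Such integrals pass to the limit, because $\Phi$ can be approximated in $L^1$ by sums of tensor products. Hence $\tilde N(U_j)/\nu\to\tilde N(U)/\nu$ weakly-$*$, and $U=\mathcal TU$ almost everywhere. After replacing $U$ by $\mathcal TU$, the equality holds for almost every $v$ and all $z$.

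The limits $g_\pm=U(\pm\infty,\cdot)$ solve $\nu g=N(g)$. By Lemma 11, each of them equals $0$ or $1$ almost everywhere. The normalization forces $g_-=1$ and $g_+=0$. ∎

### 4.3. Proof of Theorem 1.(c): Stability

Assume that $\mathcal E(0)<\infty$. By Lemma 6,
$$|u(t,x,v)-U(x_1-ct,v)|\le S_t|u_0-U| .$$
The function $g=e^{\lambda^*x_1}S_t|u_0-U|$ solves $\partial_tg+v\cdot\nabla_xg=L_{\lambda^*}g$. The transport term is skew-symmetric in $L^2(dx\,M\,dv)$. For data in the domain of the generator we thus have
$$\frac12\frac d{dt}\int\|g\|^2\,dx=\int\langle L_{\lambda^*}g,g\rangle\,dx\le\lambda^*c^*\int\|g\|^2\,dx .$$
The resulting bound $\int\|g(t)\|^2dx\le e^{2\lambda^*c^*t}\int\|g(0)\|^2dx$ extends to all data by density. Multiplying it by $e^{-2\lambda^*ct}$ gives the claim. ∎
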